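\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}
\def\e{{\rm e}}
\def\i{{\rm i}}
\def\p{\partial}
\def\dif{{\rm d}}
\def\div{\mathop{\rm div}\nolimits}
\def\Re{\mathop{\rm Re}}
\def\Im{\mathop{\rm Im}}
\def\La{\Lambda}
\def\la{\lambda}
\def\u{{\bf u}}
\def\v{{\bf v}}
\def\w{{\bf w}}
\def\mR{{\mathbb R}}
\def\mZ{{\mathbb Z}}
\def\mP{{\mathbb P}}
\def\mE{{\mathbb E}}
\def\sA{{\mathscr A}}
\def\sM{{\mathscr M}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cG{{\mathcal G}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}
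\def\cS{{\mathcal S}}
\def\leq{\leqslant}
\def\geq{\geqslant}

\begin{document}

\title[Non-uniqueness in law of stochastic Lagrangian paths]{Non-uniqueness in law of stochastic Lagrangian paths for a Leray solution of 3D Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Leray solution $\u$ of the unforced three dimensional Navier-Stokes equations for which the SDE
$$
\dif X_t=\u(t,X_t)\dif t+\sqrt2\,\dif W_t,\quad X_0=0,
$$
has two weak solutions with mutually singular laws. The initial velocity has compact support and lies in $H^s$ for all $s<\frac12$. The solution is smooth for $t>0$, satisfies the energy equality, and belongs to $L^q_tL^p_x$ whenever $p\geq2$ and $\frac3p+\frac2q>1$. The associated backward Kolmogorov equation has a discontinuous solution with smooth terminal value. This gives a negative answer to the uniqueness question of Zhang and Zhao, in its weakest sense.
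\end{abstract}

\maketitle

\section{Introduction}

We work in $\mR^3$ with viscosity one and without external force:
\begin{align}\label{NS}
\p_t\u+\u\cdot\nabla\u+\nabla p=\Delta\u,\quad \div\u=0,\quad \u|_{t=0}=\u_0.
\end{align}
By a Leray solution we mean a weak solution in $L^\infty_tL^2_x\cap L^2_t\dot H^1_x$ which attains $\u_0$ strongly in $L^2$ and satisfies the energy inequality. A diffusing particle released in the fluid at time $s$ and position $x$ obeys
\begin{align}\label{SDE}
\dif X_t=\u(t,X_t)\dif t+\sqrt2\,\dif W_t,\quad t\geq s,\quad X_s=x,
\end{align}
where $W$ is a standard Brownian motion. The Constantin-Iyer formula \cite{CI} recovers a smooth velocity from these paths. Zhang and Zhao \cite{ZZ} asked whether, for every Leray solution, \eqref{SDE} has a unique solution from every starting point.

\medskip

For drifts in $L^q_tL^p_x$ with $\frac3p+\frac2q<1$, strong well-posedness is due to Krylov and R\"ockner \cite{KR}. R\"ockner and Zhao \cite{RZ} obtained weak well-posedness on the critical line, among solutions with Krylov estimates. The energy class is supercritical. Nevertheless, it is proved in \cite{ZZ} that weak solutions exist from every point, and that the laws of the mollified equations converge for almost every $(s,x)$. Galeati \cite{Ga} proved pathwise uniqueness for almost every $x$, and for every $x$ if $\u_0\in H^{1/2}$. He conjectured that the latter assumption is unnecessary.

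\medskip

Uniqueness in law can fail for supercritical drifts that are chosen freely. Zhao \cite{Zh} gave a divergence free example in $L^p$, $p<3$; see also \cite{GG}, and \cite{SVZ,Wu} for loss of continuity in the corresponding PDE. Recently Hess-Childs and Rowan \cite{HR}, and Luo and Zhao \cite{LZ}, found divergence free drifts with a unique law but no strong solution. None of these drifts is obtained from \eqref{NS}. Nor can one use a scale invariant solution of \eqref{NS}, such as those that appear in the non-uniqueness theorems \cite{HWY,HQSZ}. Indeed, for divergence free drifts in $L^\infty_tBMO^{-1}_x$, which contains $L^\infty_tL^{3,\infty}_x$, the Kolmogorov equation has H\"older continuous solutions \cite{SSSZ}. We are therefore led to build an exact solution whose Reynolds number tends to infinity at small scales.

\medskip

Let $\omega_t$ be the canonical process on $C(\mR_+;\mR^3)$ and $\mathscr F_t$ its natural filtration.

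\begin{definition}
A probability measure $\mP$ on $C(\mR_+;\mR^3)$ belongs to $\sM^\u_{s,x}$ if, under $\mP$, we have $\omega_t=x$ for $t\leq s$, the integral $\int_s^t|\u(r,\omega_r)|\dif r$ has finite mean for all $t>s$, and
$$
f(\omega_t)-\int_s^t(\Delta f+\u\cdot\nabla f)(r,\omega_r)\dif r,\quad t\geq s,
$$
is an $\mathscr F_t$-martingale for every $f\in C^2_c(\mR^3)$. Each such $\mP$ is the law of a weak solution of \eqref{SDE}.
\end{definition}

We shall prove the following.

\begin{theorem}\label{TH}
There are a compactly supported divergence free $\u_0\in\bigcap_{s<1/2}H^s$ and a Leray solution $\u$ of \eqref{NS} which is smooth for $t>0$, satisfies the energy equality, and obeys
\begin{align}\label{LPS}
\u\in\bigcap_{T>0}L^q([0,T];L^p(\mR^3)),\quad p\in[2,\infty],\ q\in[1,\infty],\quad \tfrac3p+\tfrac2q>1.
\end{align}
For each $(s,x)\neq(0,0)$, SDE \eqref{SDE} has a unique strong solution, with law $\mP_{s,x}$. At the remaining point the following hold.
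\begin{enumerate}[(i)]
\item (Non-uniqueness in law) There are $\mP^0,\mP^1\in\sM^\u_{0,0}$ which are mutually singular on $\mathscr F_t$ for every $t>0$.
\item (Approximation) Each $\mP^\iota$, $\iota=0,1$, is the weak limit of $\mP_{0,y}$ along a sequence $0\neq y\to0$.
\item (Loss of continuity) There are $T>0$ and $f\in C^\infty_c(\mR^3)$ such that $x\mapsto\mE^{\mP_{0,x}}f(\omega_T)$ has no limit as $x\to0$. Moreover, the bounded solution on $(0,T]\times\mR^3$ of
$$
\p_th+\Delta h+\u\cdot\nabla h=0,\quad h(T)=f,
$$
has no limit at $(0,0)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The Krylov estimates of \cite[Theorem 1.1 and Lemma 3.4]{ZZ} are uniform in the starting point and pass to weak limits. By (ii), both $\mP^0$ and $\mP^1$ satisfy them, so these estimates do not restore uniqueness. By (iii), no choice of a law at the origin gives a Feller family, and the Kolmogorov equation need not have a continuous solution. The continuity of solutions to this equation was left open in \cite{ZZ}.
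\end{remark}

\begin{remark}
The exponents are sharp. Condition \eqref{LPS} covers the whole supercritical side of the line treated in \cite{RZ}. By the Yamada-Watanabe theorem pathwise uniqueness also fails, so $H^{1/2}$ in Galeati's theorem cannot be replaced by any $H^s$ with $s<\frac12$.
\end{remark}

\begin{remark}
We do not know whether $\u$ is the only Leray solution with datum $\u_0$. The theorem also leaves open whether a fixed mollification of $\u$ selects one element of $\sM^\u_{0,0}$.
\end{remark}

The velocity is a sum of long, thin shear jets at scales $r_j\downarrow0$, pointing in different directions. Each jet is at rest near its axis. A particle near the origin is ignored by all the jets. A particle slightly farther out is thrown by each jet into the moving part of the next larger one. Shears that alternate in direction across scales are also used in \cite{HR}.

The difficulty is to make this sum solve \eqref{NS}. An infinite jet is an exact solution but has infinite energy. Cutting it off creates errors, which the pressure spreads to all other jets. These jets may amplify an error by the exponential of their Reynolds numbers. The key point is Proposition \ref{Jet}: a jet can be closed off by a compactly supported correction, with compactly supported pressure, leaving a residual that is exponentially small and exponentially flat at $t=0$.

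Several known ideas enter its proof. The slow variable along the jet is that of Chemin, Gallagher and Paicu \cite{CGP}. Stresses are cancelled by plane waves, as in convex integration \cite{DS}. That waves placed in the initial datum act as a force while they decay is the mechanism of Coiculescu and Palasek \cite{CP}; compare also the matching of a stress by pulses in OpenAI's forced blow-up construction, as presented in \cite{LR}. Here we need to match the full time dependence of the stress, and to exponential accuracy.

\medskip

Section 2 constructs one closed jet. In Section 3 we add up the jets and prove Theorem \ref{TH}. The Appendix contains two linear lemmas. We use the following conventions:
\begin{itemize}
\item $C$ and $c$ are positive constants that may change from line to line, and $x_\perp:=(x_2,x_3)$.
\item $\cN(U,P):=\p_tU-\Delta U+\div(U\otimes U)+\nabla P$ is the residual of $(U,P)$.
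\item A cutoff at scale $\ell$ takes values in $[0,1]$ and satisfies $|\p^\alpha\chi|\leq C(C/\ell)^{|\alpha|}|\alpha|!^2$. We fix an even cutoff $\zeta$ on $\mR$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$.
\end{itemize}

\section{Localized jets with exponentially small residual}

In this section $\La$ is a large integer, $I:=[0,2\La]$, and $g=\La^{-p}$ for a fixed $p\geq5$. We first fix some notation.
\begin{itemize}
\item We write $f=\cO(\delta)$ on a time interval if, for some $C$ independent of $\La$ and all space-time multi-indices $\beta$,
$$
\|\p^\beta f(t)\|_{L^2\cap L^\infty}\leq\delta\La^{C(1+|\beta|)}|\beta|!^4 .
$$
This notation absorbs derivatives, fixed powers of $\La$ and factors $\cO(1)$. We call $f$ \emph{negligible}, and write $f\approx0$, if $f=\cO(\e^{-\La})$.
\item $\cG_\rho$ is the Banach algebra with norm $\|a\|_\rho:=\sum_\alpha\rho^{|\alpha|}|\alpha|!^{-4}\|\p^\alpha a\|_\infty$. A derivative maps $\cG_\rho$ to $\cG_{(1-1/\La)\rho}$ with norm at most $C\La^4/\rho$.
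\item For $1\leq D\leq L$, put $A:={\rm diag}(L,D,D)$ and $y:=A^{-1}x$. In the variable $y$ let
$$
\Omega:=[-2,2]^3\setminus\{|y_1|<1,\ |y_3|<1\},\quad \Omega_0:=\Omega\setminus\{|y_\perp|_\infty<1\}.
$$
Thus $\Omega$ consists of two ends joined by two plates, and $\Omega_0$ avoids the $y_1$-axis. A superscript $\sigma$ denotes the closed $\sigma$-neighbourhood in the maximum norm. The antidivergences $\cB$ and $\cR$ on these sets are given in Lemma \ref{Div}.
\item Let $c_1,\dots,c_\La$ be the Lagrange coefficients for extrapolation from the nodes $r^2$, $1\leq r\leq\La$, to $0$. Then $|c_r|=2\La!^2/((\La-r)!(\La+r)!)\leq2$, $\sum c_r=1$, and $\sum c_rr^{2m}=0$ for $0<m<\La$. By Taylor expansion,
\begin{align}\label{phi}
\phi(z):=\sum_{r=1}^\La c_r\e^{-r^2z}\quad\mbox{satisfies}\quad|\phi(z)-1|\leq\e^{-2\La}\ \mbox{ for complex }|z|\leq\La^{-2}.
\end{align}
\end{itemize}
Our iterations lose derivatives, so we stop them after $\La$ steps. Suppose that $\|\cdot\|_{(s)}$, $0\leq s\leq\La+1$, are decreasing norms, and that $\Phi$ maps the unit ball of $\|\cdot\|_{(s)}$ into that of $\|\cdot\|_{(s+1)}$ with Lipschitz constant $1/3$. Then
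\begin{align}\label{iter}
X:=\Phi^\La(0)\quad\mbox{satisfies}\quad\|X-\Phi(X)\|_{(\La+1)}\leq3^{-\La}.
\end{align}

\subsection{Superpositions of exponentials}
For $a\geq0$ and $\la\in\mathbb C$ put
$$
\gamma_a(\la):=g|\Re\la|+g^{-1}|\Im\la|+4\La(a-\Re\la)^+.
$$
For a Banach space $X$, let $\sA_a(X)$ be the space of $X$-valued measures $\nu$ on $\mathbb C$ with norm $\int\e^{\gamma_a}\dif|\nu|<\infty$. We write its elements as $f(t)=\int\e^{-\la t}\nu(\dif\la)$ and call $\la$ a \emph{rate}. All operations are performed on the measures: products are convolutions, and $\p_t$ is multiplication by $-\la$.

\begin{lemma}\label{Time}
\begin{enumerate}[(i)]
\item If $X$ is a Banach algebra, then $\sA_a\cdot\sA_b\subset\sA_{a+b}\subset\sA_a$, with constants one. For $t\in I$ we have $\|\p_t^kf(t)\|_X\leq k!(2/g)^k\e^{-at}\|f\|_{\sA_a}$.
\item Let $\Gamma f$ be the restriction of $f\in\sA_a$ to the rates with $\Re\la>a-\frac12$ and $|\la|<2\La/g$. Then $\Gamma f\approx f$.
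\item There is a linear map $f\mapsto f^\natural$ on $\sA_a$, of norm at most $C\La$, which moves rates vertically by at most $g$, such that $f^\natural\approx f$ and all rates of $f^\natural$ satisfy $|\Im\la|\geq g^2$.
\item Let $\cL:=2g\mZ\cap[1,3\La/g]$. There is a linear map $f\mapsto f^\flat=\sum_{\la\in\cL}f_\la\e^{-\la t}$ on $\sA_2$, of norm at most $C$, such that $f^\flat\approx f$.
\item The function $t^k$ is represented in $\sA_0$ with norm at most $Ck!g^{-k}$.
\end{enumerate}
Here $f'\approx f$ means $\sup_I\|\p_t^k(f-f')\|_X\leq C\e^{-\La}k!(C/g)^k\|f\|_{\sA_a}$ for all $k$. The three maps commute with complex conjugation and with linear operations in $X$.
\end{lemma}

\begin{proof}
We have $\gamma_{a+b}(\la+\la')\leq\gamma_a(\la)+\gamma_b(\la')$. For $t\in I$,
$$
|\la|^k|\e^{-\la t}|\e^{-\gamma_a(\la)}\leq k!(2/g)^k\exp\{-at-g|\la|/2-2\La(a-\Re\la)^+\}.
$$
This gives (i) and (ii). For (iii), multiply $\e^{-\la t}$ by $\phi(\pm\i g\La^{-2}t)$, where $\pm$ is the sign of $\Im\la$; for real $\la$ average the two choices. Then use \eqref{phi} and Cauchy's estimate.

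For (iv), first apply $\Gamma$. Write $\la=\la'+2gz$, with $\la'$ a nearest point of $2g\mZ$. The Taylor coefficients of ${\rm arsinh}$ have absolute sum $\pi/2$. Hence
$$
\e^{-\la t}=\e^{-\la't}\sum_{m\geq0}b_m(z)\sinh^m(2gt),\quad\sum_m|b_m(z)|\leq\e^{\pi|z|/2}\leq C\e^{|\Im\la|/g}.
$$
Keep the terms with $m\leq\La$. Their rates lie in $\cL$, and $\sinh^m(2gt)$ has norm at most $\e^{C\La^2g}\leq C$ in $\sA_0$. In the complex $g/2$-neighbourhood of $I$, the remaining terms add up to at most $C\e^{\gamma_2(\la)}(Cg\La)^\La$. Finally, (v) is Cauchy's formula $t^k=\frac{k!}{2\pi\i}\oint_{|z|=g}\e^{zt}z^{-k-1}\dif z$.
\end{proof}

\subsection{Cancelling a stress by decaying waves}
The next result cancels a small, slowly varying stress during the whole interval $I$, without enlarging its support much.

\begin{proposition}\label{Wave}
There is an absolute constant $N$ with the following property. Fix $p\geq5$ and $p'$, and let $\La$ be large. Assume that
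$$
\rho=g^{-N},\quad\La^2\rho\leq D\leq L\leq\La^{p'},\quad\Omega'\in\{\Omega,\Omega_0\},\quad0\leq\sigma\leq\sigma'-\La^{-1},\quad\sigma'\leq\tfrac14.
$$
Let $v\in\sA_0(\cG_\rho)$ be a real vector field with $\|v\|\leq g^N$. Let $S\in\sA_2(\cG_\rho)$ be a real symmetric matrix field supported in $A\Omega'^\sigma$, with $\|S\|\leq\delta\leq g^N$. Then there is a smooth pair $(Z,Q)=\cO(\sqrt\delta+\e^{-\La})$ supported in $I\times A\Omega'^{\sigma'}$ such that
$$
\div Z=0,\quad\int x\times Z\,\dif x=0,\quad|\nabla Z|\leq g^{-5}\sqrt\delta+\e^{-\La/2},
$$
and
\begin{align}\label{W1}
\cN(Z,Q)+\div(v\otimes Z+Z\otimes v+S)\approx0\quad\mbox{on }I.
\end{align}
The constants in $\cO$ and $\approx$ depend only on $p$ and $p'$.
\end{proposition}

\begin{proof}
{\it Step 1: spaces.} Let $\psi$ be a cutoff at scale $D/\La$ which vanishes on $A\Omega'^\sigma$ and equals $1$ outside $A\Omega'^{\sigma+1/(4\La)}$. Put $\chi:=\e^{-\La\psi}$. Since $D\geq\La^2\rho$, we have $\|\chi\|_\rho\leq C$ and $\|\nabla\log\chi\|_\rho\leq C/\rho$.

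Let $h:=g^{13}$. We use series $Z=\sum_{\xi\in h\mZ^3}Z_\xi(t,x)\e^{\i\xi\cdot x}$, treated as families of amplitudes, with norms
$$
|Z|_l:=\sum_\xi\e^{g|\xi|}\|\chi^{-l}Z_\xi\|_{\sA_l(\cG_{\rho_s})},\quad l=1,2,\quad\rho_s:=(1-1/\La)^{2s}\rho .
$$
Put $\langle Z\rangle:=Z_0$, and write $\nabla=\i\xi+d$, where $d$ differentiates the amplitude. Then
$$
|Z\otimes Z'|_2\leq|Z|_1|Z'|_1,\quad|Z|_1\leq C|Z|_2,\quad|v\otimes Z|_1\leq\|v\||Z|_1 .
$$
The operators $d$ and $d^2$ have norm at most $C\La^4/\rho$ from level $s$ to level $s+1$. In this proof $\Gamma$ is taken with $a=1$ and also discards the modes with $|\xi|\geq2\La/g$. By the weight $\e^{g|\xi|}$, its error is still negligible.

{\it Step 2: waves.} Let $e$ run over the nine unit vectors $e_i$ and $(e_i\pm e_j)/\sqrt2$, $i<j$. Then $\sum_ee\otimes e=3\,{\rm Id}$, and each symmetric matrix can be written as $E=\sum_e\ell_e(E)\,e\otimes e$ with fixed linear forms $\ell_e$. Choose pairwise non-parallel integer vectors $k_e\perp e$. For $\la\in\cL$ choose $\xi_{e,\la}\in h\mathbb Nk_e$ with $||\xi_{e,\la}|^2-\la/2|\leq Ch/g$. The vectors $\pm\xi_{e,\la}$ are all distinct.

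Let $\beta_\la:=C_0\sqrt\delta\,\e^{-\gamma_1(\la/2)}$, where $C_0$ is a large absolute constant. For a non-oscillating symmetric field $E$ with $|E|_2<\infty$ and $E^\flat=\sum E_\la\e^{-\la t}$, define
$$
B:=\sum_{e,\la}\beta_\la\chi\,e\cos(\xi_{e,\la}\cdot x)\e^{-\la t/2},\qquad
\cC E:=\sum_{e,\la}\frac{\ell_e(E_\la)}{\beta_\la\chi}\,e\cos(\xi_{e,\la}\cdot x)\e^{-\la t/2}.
$$
Since $2\gamma_1(\la/2)=\gamma_2(\la)$,
\begin{align}\label{W2}
|B|_1\leq g^{-3}\sqrt\delta,\quad|\cC E|_1\leq C|E|_2/(C_0\sqrt\delta).
\end{align}
Moreover,
\begin{align}\label{W3}
\langle B\otimes B\rangle=\pi_0\,{\rm Id},\quad\pi_0:=\tfrac32\chi^2\sum_\la\beta_\la^2\e^{-\la t},\qquad
\langle B\otimes\cC E+\cC E\otimes B\rangle=E^\flat.
\end{align}

{\it Step 3: iteration.} The unknown is $X=(Z',Q',E)$, where $Z'$ and $Q'$ have no zero mode. Its norm is
$$
\max\big\{(|Z'|_1+|Q'|_1)/(g^4\sqrt\delta),\ |E|_2/(2\delta)\big\}.
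$$
Put $H:=B+\cC E$, $Z:=H+Z'$ and $T:=Z\otimes Z+v\otimes Z+Z\otimes v$. On a mode $\xi\neq0$, the equations to be solved are
\begin{align}\label{W4}
(\p_t+|\xi|^2)Z'+\i\xi Q'=F,\qquad\i\xi\cdot Z'=-d\cdot Z,
\end{align}
where
$$
F:=(2\i\xi\cdot d+d\cdot d)Z-dQ'-(\i\xi+d)\cdot T-(\p_t+|\xi|^2)H.
$$
Let $\Pi$ be the orthogonal projection onto $\xi^\perp$. Let $\cS$ apply $\natural$ and then divide the coefficient of $\e^{-\la t}$ by $|\xi|^2-\la$. Then $(\p_t+|\xi|^2)\cS f=f^\natural$, and $\cS$ has norm at most $g^{-3}$. Define $\Phi(X)=(Z^+,Q^+,E^+)$ by
\begin{align*}
Z^\parallel&:=\i\xi|\xi|^{-2}\,\Gamma(d\cdot Z),\qquad Z^+:=Z^\parallel+\cS\Pi\Gamma F,\\
Q^+&:=-\i|\xi|^{-2}\xi\cdot\big(\Gamma F-(\p_t+|\xi|^2)Z^\parallel\big),\\
E^+&:=-S-\langle Z\otimes Z-B\otimes B-B\otimes\cC E-\cC E\otimes B\rangle .
\end{align*}

We estimate $\Phi$ on the unit ball. The term $(\p_t+|\xi|^2)H$ has norm at most $Chg^{-4}\sqrt\delta$ and is orthogonal to $\xi$. So it does not enter $Q^+$, and it contributes at most $g^5\sqrt\delta$ to $Z^+$. Every other term of $Z^+$ or $Q^+$ contains a factor $d$, $v$ or a second $Z$. On the range of $\Gamma$, the operators $\p_t$, $|\xi|$ and $|\xi|^{-1}$ are bounded by absolute powers of $g^{-1}$. These terms thus contribute at most $g^{-C}(\rho^{-1}+\|v\|+\sqrt\delta)\sqrt\delta$, which is at most $g^5\sqrt\delta$ if $N$ is large.

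Next, $E^++S$ consists of $\cC E\otimes\cC E$ and of terms containing $Z'$. By \eqref{W2} its norm is at most $C(C_0^{-2}+g)\delta$. Also $|S|_2\leq\delta$, because $\chi=1$ on the support of $S$. The map $\Phi$ is quadratic, so the same estimates bound its Lipschitz constant by $C(C_0^{-2}+g)\leq1/3$.

Take $X$ from \eqref{iter}. All rates and frequencies of $Z'$ and $Z^+$ are bounded by a power of $\La$. Hence \eqref{W4} holds up to negligible errors on bounded sets of polynomial volume. For the zero mode, $v\otimes Z$ does not contribute, and \eqref{W3} gives
$$
\langle Z\otimes Z\rangle+S=\pi_0\,{\rm Id}+E^\flat-E^+\approx\pi_0\,{\rm Id}.
$$
Therefore $Z$ and $Q:=Q'-\pi_0$ satisfy \eqref{W1} and $\div Z\approx0$ on such sets. They are real, since $\Phi$ commutes with conjugation.

{\it Step 4: supports.} Multiply $(Z,Q)$ by $\zeta(t/\La)$ and by a cutoff which equals $1$ on $A\Omega'^{\sigma+1/(4\La)}$ and is supported in $A\Omega'^{\sigma+1/(2\La)}$. Wherever these factors differ from $1$, either $t\geq\La$ or $\chi=\e^{-\La}$. So the errors are negligible. Remove the negligible divergence with $\cB$.

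Every mode of $Z$ has $|\xi|\geq h$. Integrating by parts $\La$ times gains a factor $(C\La^4/(h\rho))^\La$, and shows that $\int x\times Z\,\dif x$ is negligible. We remove it by subtracting multiples of three fixed divergence free bumps supported in $A\Omega'$. The bounds on $Z$ and $Q$ follow from \eqref{W2}.
\end{proof}

\subsection{Closing a jet}
Let $f_0$ be a function of $x_\perp$, supported in the unit disc, even in $x_2$ and odd in $x_3$. Assume that $|\p^\alpha f_0|\leq\La^{3(1+|\alpha|)}|\alpha|!^2$. Put $f(t):=\e^{t\Delta_\perp}f_0$ and
\begin{align}\label{M}
M:=\zeta(\La^3t)\Big(\zeta(x_1/L)\,\p_3f,\ 0,\ -L^{-1}\zeta'(x_1/L)f\Big).
\end{align}
This field is divergence free. For $|x_1|\leq L$ and $t\leq\La^{-3}$ it is an exact shear solution with zero pressure.

\begin{proposition}\label{Jet}
There is an absolute constant $q$ such that, for each $q'\geq q$, the following holds with some $\kappa>0$. Let $\La$ be large, $\La^q\leq D\leq\La^{q'}$ and $L=D^2$. Then there is a smooth pair $(Y,P)$ supported in $I\times A\Omega^{1/4}$ with
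$$
\div Y=0,\quad|\nabla Y|\leq\La^{-2},\quad\|(Y,P)(t)\|_{H^m}\leq C_m\La^{C_m},
$$
such that for all $m$,
\begin{align}
\|\cN(M+Y,P)(t)\|_{H^m}&\leq C_m\exp\{-\tfrac1{10}\max(\La,t^{-\kappa})\},&&t\leq\La^{-3},\label{J1}\\
\|\cN(M+Y,P)(t)\|_{H^m}&\leq C_m\e^{-\La/10}+C_m\La^{C_m}\|f(t)\|_{H^{m+3}},&&t\geq\La^{-3}.\label{J2}
\end{align}
\end{proposition}

\begin{proof}
In Steps 1--3 we take $g=\La^{-20}$ and $R:=g^{-4}$. Exponents in bounds of the form $g^{-C}$ are absolute, and in particular independent of $D$. We use the symbol spaces $S^\sigma_\theta$ and the truncated resolvent kernels $k_\la$ of Lemma \ref{Symb}. All objects in these steps are equivariant under the reflections $x_2\mapsto-x_2$ and $x_3\mapsto-x_3$.

{\it Step 1: exponential form of the jet.} Put $f_1(t):=\sum_rc_rf(t+2gr^2)$. By Taylor's formula of order $\La$, each derivative of $f_1-f$ gains a factor $(Cg\La^{12})^\La$. So $f_1\approx f$. Represent each summand by
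$$
\e^{s\Delta_\perp}f_0=\frac1{2\pi\i}\int\e^{-\la s}(-\Delta_\perp-\la)^{-1}f_0\,\dif\la,\quad s=t+2gr^2,
$$
where the contour is the suitably oriented boundary of the $g$-neighbourhood of $[0,\infty)$. Discard the part $\Re\la\geq\La/g$, and replace the resolvent by convolution with $k_\la$. Both errors are negligible. Finally multiply by $\phi(3t)\in\sA_2$. We obtain $\tilde f\approx\phi(3t)f$ on $I$, supported in $|x_\perp|\leq R$, with norm at most $g^{-C}$ in $\sA_2(S^{-3/2}_{g^5})$.

Let $\tilde M$ be given by \eqref{M} with $\tilde f$ in place of $\zeta(\La^3t)f$.

{\it Step 2: correction near the ends.} Write
$$
U=(w_1,w_\perp/L)(t,y_1,x_\perp),\qquad P=\pi(t,y_1,x_\perp)/L,\qquad y_1=x_1/L .
$$
In this step $\nabla=(\p_{y_1},\nabla_\perp)$. The field $\tilde M$ corresponds to $w^0:=(\zeta(y_1)\p_3\tilde f,0,-\zeta'(y_1)\tilde f)$. On $|x_\perp|\leq5D$, the equation $\cN(U,P)=0$ for divergence free $U$ reads
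$$
(\p_t-\Delta_\perp)w+(0,\nabla_\perp\pi)=F(w,\pi):=-L^{-1}w\cdot\nabla w+L^{-2}\big(\p_{y_1}^2w-\eta\,\p_{y_1}\pi\,e_1\big),
$$
where $\eta:=\zeta(|x_\perp|/5D)$. We seek $w=w^0+w'$ with
$$
(w'_1,w'_\perp,\pi)\in\sA_2\big(S^{-3/2}_\theta\times S^{-1/2}_\theta\times S^{1/2}_\theta\big),\quad\theta=\theta_s:=(1-1/\La)^{10s}g^5 .
$$
Let $\cS$ now apply $\natural$ and then convolve the coefficient of $\e^{-\la t}$ with $k_\la$. Then $(\p_t-\Delta_\perp)\cS$ is the identity up to a negligible error. Define $\Phi(w',\pi)=(w^+,\pi^+)$ by
$$
\pi^+:=\Delta_\perp^{-1}\div\Gamma F,\qquad w^+:=\cS\big(\Gamma F-(0,\nabla_\perp\pi^+)\big).
$$
Then $\div w^+=0$ exactly. Multiplication by $\eta$ maps $S^{1/2}_\theta$ to $S^{-3/2}_\theta$ with norm at most $CD^2=CL$. So, by Lemma \ref{Symb}, both $\Phi$ and its Lipschitz constant are bounded by $g^{-C}/L$ on the unit ball.

For $|y_1|<1$, $w^0$ is a parallel flow independent of $y_1$. Hence all iterates are supported in $1\leq|y_1|\leq2$. By \eqref{iter} we get $(w',\pi)$ of norm at most $g^{-C}/L$, whose counterpart $(U',P')$ in the variable $x$ satisfies
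\begin{align}\label{J3}
\div U'=0,\qquad\cN(\tilde M+U',P')\approx(\p_t-\Delta_\perp)\tilde M\quad\mbox{on }I\times\{|x_\perp|\leq5D\}.
\end{align}

{\it Step 3: removing the tails.} Let $\chi:=\zeta(y_2)\zeta(y_3)$. For a vector field $U$ write $U^\sharp(y):=A^{-1}U(Ay)$, so that $\div_yU^\sharp=\div_xU$. On $\frac12\leq|y_\perp|_\infty\leq3$, the symbol bounds show that $U'^\sharp$ and $D^{-2}P'$ are at most
$$
\varepsilon:=g^{-C}L^{-2}D^{-3/2}
$$
in $\sA_2(\cG_{cg^5})$, in the variable $y$. The function $\div(\chi U')$ has mean zero and is supported in $A\Omega_0$. Define $v$ and $G$ by
$$
v^\sharp:=\chi U'^\sharp-\cB\div(\chi U'^\sharp),\qquad G:=\cN(v,\chi P')-\chi\,\cN(U',P'),
$$
where $\cB$ takes values supported in $\Omega_0^{1/32}$. Then $\div v=0$, and $G^\sharp$ is supported in $\Omega_0^{1/32}$ with norm at most $g^{-C}\varepsilon$. On the support of $\tilde M$ we have $\chi=1$ and $v=U'$. Therefore \eqref{J3} gives
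$$
\cN(\tilde M+v,\chi P')\approx G+(\p_t-\Delta_\perp)\tilde M .
$$

Compactly supported divergence free fields have mean zero, so $\int G\,\dif x\approx0$. Subtract from $G$ its mean times a symmetric bump of integral one in $A\Omega_0$. The moments $\int y_iG_j^\sharp\dif y$, $i\neq j$, vanish by symmetry. Thus $G\approx\div S$, where $S(Ay):=A(\cR G^\sharp)(y)A$ is symmetric and supported in $A\Omega_0^{1/16}$. In the variable $x$,
$$
\|S\|_{\sA_2(\cG_{cg^5D})}\leq g^{-C}L^2\varepsilon\leq D^{-1},
$$
provided that $q$ is large. Multiply $v$ by a cutoff which vanishes for $|y_\perp|_\infty\leq\frac12$ and equals $1$ for $|y_\perp|_\infty\geq\frac34$. The product has norm at most $g^{-C}/L$ in the same space.

Apply Proposition \ref{Wave} to this product and to $S$, with $\Omega'=\Omega_0$, $\sigma=\frac1{16}$, $\sigma'=\frac18$ and $\delta=1/D$. The resulting $Z$ does not meet the support of $\tilde M$. Put
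$$
Y_0:=\zeta(t/\La)v+Z,\qquad P_0:=\zeta(t/\La)\chi P'+Q .
$$
Then $|\nabla Y_0|\leq\La^{-3}$ for large $q$, and $\cN(\tilde M+Y_0,P_0)\approx(\p_t-\Delta_\perp)\tilde M$ on $I$.

Now $\tilde f\approx\phi(3t)f$, so $(\p_t-\Delta_\perp)\tilde f\approx3\phi'(3t)f$. By \eqref{phi}, $\tilde M\approx M$ and $\cN(M+Y_0,P_0)\approx0$ for $t\leq\La^{-3}$. For later times, $M$, $\tilde M$ and their time derivatives are bounded by $f$, up to powers of $\La$ and negligible errors. This gives \eqref{J2} for $(Y_0,P_0)$. Also $\int x\times(M+Y_0)\dif x=0$, by symmetry and by Proposition \ref{Wave}.

{\it Step 4: flatness at $t=0$.} Let $b$ be a large integer, $\La_k:=\La^{b^k}$ and $\sigma_k:=\frac14-2^{-k-3}$. We construct $(Y_k,P_k)$ supported in $I\times A\Omega^{\sigma_k}$ such that $U_k:=M+Y_k$ is divergence free, $\int x\times U_k\,\dif x=0$, and for all $\beta$,
\begin{align}\label{Hk}
\begin{aligned}
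\|\p^\beta(U_k,P_k)(t)\|_{L^2\cap L^\infty}&\leq\La_{k+1}^{1+|\beta|}|\beta|!^4,&&t\geq0,\\
\|\p^\beta\cN(U_k,P_k)(t)\|_{L^2\cap L^\infty}&\leq\e^{-\La_k}\La_{k+1}^{1+|\beta|}|\beta|!^4,&&t\leq1/\La_{k+1}.
\end{aligned}
\end{align}
For $k=0$ this is Step 3, if $b$ is large. We also require $L\leq\La_1$.

Assume \eqref{Hk}. We now use the notation of this section with $\La':=\La_{k+1}$ in place of $\La$, and with $g=\La'^{-5}$. Apply the Navier-Stokes scaling with the new unit of length $\ell:=\La'^{-N'}$, where $N'$ is a large absolute constant. In the new units, a derivative in \eqref{Hk} costs at most $\La'\ell$ instead of $\La'$, and $|U_k|\leq\La'\ell$.

Let $v$ and $G$ be the Taylor polynomials in $t$, of degree $\La'-1$, of $U_k$ and $\cN(U_k,P_k)$. On $[0,2\La']$ the remainders gain a factor $(C\La'^6\ell)^{\La'}$, so they are negligible. By Lemma \ref{Time}(v), $v$ has norm at most $C\La'\ell\leq g^N$ in $\sA_0(\cG_{g^{-N}})$.

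At $t=0$, all time derivatives of $\cN(M,0)$ are supported in the ends of the jet. So the coefficients of $G$ are supported in $\ell^{-1}A\Omega^{\sigma_k}$. They have zero mean and zero torque, because $\int U_k$ and $\int x\times U_k$ vanish for all $t$. Apply $\cR$ to each coefficient in the variable $y$, with radius $\La'^{-3}$, using half of the margin $\sigma_{k+1}-\sigma_k$. Multiply the result by $\phi(2t)$. For $N'$ large this gives $S$ with
$$
\div S=\phi(2t)G,\qquad\|S\|_{\sA_2(\cG_{g^{-N}})}\leq\La'^C\e^{-\La_k}\leq\e^{-\La_k/2}=:\delta.
$$

Proposition \ref{Wave}, with $\Omega'=\Omega$ and the matrix $\ell^{-1}A$, yields $(Z,Q)$. By \eqref{W1} and \eqref{phi},
$$
\cN(U_k+Z,P_k+Q)\approx G-\div S\approx0\quad\mbox{for }t\leq\La'^{-2}/2.
$$
Return to the old units and put $(Y_{k+1},P_{k+1}):=(Y_k+Z,P_k+Q)$. All losses in this step are absolute powers of $\La'$. Hence \eqref{Hk} holds at level $k+1$ if $b$ was chosen large enough, independently of $k$.

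The increment $(Z,Q)$ and its time derivative are at most $C_m\e^{-\La_k/5}$ in $H^m$, and the same holds for higher time derivatives. So $(Y_k,P_k)$ converges to a smooth pair $(Y,P)$ with the stated bounds. For all $t$,
$$
\|\cN(M+Y,P)-\cN(U_k,P_k)\|_{H^m}\leq C_m\e^{-\La_k/10}.
$$
Taking $k=0$ gives \eqref{J2} and the bound $C_m\e^{-\La/10}$ for $t\leq\La^{-3}$. If $1/\La_{k+2}<t\leq1/\La_{k+1}$, the residual is at most $C_m\e^{-\La_k/10}$, and $\La_k\geq t^{-1/b^2}$. This proves \eqref{J1} with $\kappa=b^{-2}$.
\end{proof}

\section{Proof of Theorem \ref{TH}}

Put
$$
\mu_j:=2^{j^3},\quad K_j:=2^j,\quad k_j:=\mu_j/K_j,\quad V_j:=\mu_jK_j^4,\quad r_j:=(\mu_1\cdots\mu_j)^{-1}.
$$
As $j\to\infty$, for fixed $l$ and $C$,
\begin{align}\label{par}
\mu_{j+l}=\mu_j^{1+o(1)},\qquad K_j^C\mu_{j-1}=o(\mu_j),\qquad\mu_j=r_j^{-o(1)}.
\end{align}
Fix an integer $J\geq2q+10$, and let $n_j:=(\cos\frac{\pi j}J,\sin\frac{\pi j}J,0)$. By \emph{$j$-coordinates} we mean those with axes $n_j,n_j^\perp,e_3$, unit of length $r_j$ and unit of time $r_j^2$. In $j$-coordinates we omit the index $j$. We only use $j\geq j_0$, where $j_0$ is large.

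\subsection{The jets}
We work in $j$-coordinates. Let $\vartheta_0$ be an even cutoff which equals $1$ for $2K^2\leq|x|\leq K^6$, and vanishes for $|x|\leq K^2$ and for $|x|\geq2K^6$. Fix a nonzero even cutoff $\beta$ supported in $[-\frac14,\frac14]$, and put
$$
\psi_0(x):=\sum_{i=-k}^{k-1}(-1)^ia_i\,\beta(x-i-\tfrac12),\qquad a_i:=\binom{2k-1}{k+i}\Big/\binom{2k-1}{k}.
$$
This function is odd and is supported in $\frac14\leq|x|\leq k$. Let $\vartheta$ and $\psi$ be the heat flows of $\vartheta_0$ and $\psi_0$. We have $|\hat\psi_0(\xi)|\leq C\sqrt k\,|\hat\beta(\xi)||\sin(\xi/2)|^{2k-1}$. Splitting the frequencies at $|\xi|=1$ gives
\begin{align}\label{dec}
\|\p_x^m\psi(t)\|_\infty\leq C_m(\e^{-t}+\e^{-k}).
\end{align}
The same bound holds in $L^2$ with an extra factor $\sqrt k$.

Let $\La:=\mu^2$. After rescaling lengths by $\La^2$, the stream function $f_0:=V\vartheta_0(x_2)\psi_0(x_3)$ satisfies the assumptions preceding \eqref{M}. We apply Proposition \ref{Jet}, choosing the width and the length so that in the original units they are
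$$
D_j:=r_{j-J}/100=\mu_j^{J+o(1)}r_j,\qquad L_j:=D_j^2/(\mu_j^4r_j).
$$
This is allowed with $q'=J$. Denote the resulting fields, in the original units, by $M_j,Y_j,P_j$, and put $U_j:=M_j+Y_j$.

In $j$-coordinates, $M_j$ vanishes for $t\geq2\mu^2$, and $(Y_j,P_j)$ vanishes for $t\geq2\mu^{10}$. All three have $H^m$ norms at most $C_m\mu^{C_m}$, and
\begin{align}\label{b1}
\|\nabla^mM_j(t)\|_\infty\leq C_mV(\e^{-t}+\e^{-k}),\qquad\int_0^\infty\|\nabla Y_j\|_\infty\dif t\leq2\mu^{-2},
\end{align}
\begin{align}\label{b2}
\|\cN(U_j,P_j)(t)\|_{H^m}\leq C_m\mu^{C_m}
\begin{cases}\exp\{-\frac1{10}\max(\mu^2,t^{-\kappa})\},&t\leq\mu^2,\\ \e^{-k},&t\geq0.\end{cases}
\end{align}

In the original units, $M_j(0)$ is supported in
$$
\Sigma_j:=\{|x\cdot n_j|\leq2L_j,\ |x\cdot n_j^\perp|\leq2K_j^6r_j,\ r_j/4\leq|x_3|\leq r_{j-1}/K_j\}.
$$
The heat kernel gives
\begin{align}\label{b3}
|\nabla^mM_j(t,x)|\leq C_mr_j^{-C_m}\exp\{-{\rm dist}(x,\Sigma_j)^2/4t\}.
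\end{align}
The field $Y_j$ is supported in $\{|x\cdot n_j|\leq3L_j,\ |x\cdot n_j^\perp|\leq3D_j,\ |x_3|\leq3D_j\}$, and it vanishes on
$$
\Xi_j:=\{|x\cdot n_j|<3L_j/4,\ |x_3|<3D_j/4\}.
$$

\begin{lemma}\label{Sep}
For $i\neq j$, the spatial support of $Y_j$ is at distance at least $D_j/2$ from $\Sigma_i$, and it is disjoint from that of $Y_i$.
\end{lemma}

\begin{proof}
If $i>j$, both $\Sigma_i$ and the support of $Y_i$ lie in $\{|x|\leq5L_i,\ |x_3|\leq3D_i\}$. This set is deep inside $\Xi_j$, since $L_i/L_j$ and $D_i/D_j$ are at most $\mu_j^{-1+o(1)}$. If $i\leq j-J$, then $|x_3|\geq25D_j$ on $\Sigma_i$.

Finally let $j-J<i<j$. On $\Sigma_i$ we have $|x_3|\leq100D_j/K_i$ and $|x\cdot n_i^\perp|\leq D_j$. A point in the support of $Y_j$ with $|x_3|<3D_j/4$ has $|x\cdot n_j|\geq3L_j/4$. As $n_i$ and $n_j$ make an angle at least $\pi/J$, such a point has $|x\cdot n_i^\perp|\geq cL_j\gg D_j$.
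\end{proof}

\subsection{The Leray solution}
Put $\v:=\sum_{j\geq j_0}U_j$ and ${\bf F}:=\cN(\v,\sum_{j\geq j_0}P_j)$. Both vanish for $t\geq1$. Let $t_j:=\mu_j^{1/2}r_j^2$ for $j\geq j_0$, let $t_{j_0-1}:=\infty$, and put $I_j:=[t_j,t_{j-1})$.

\begin{lemma}\label{Res}
For $j\geq j_0$ and $t\in I_j$,
$$
\|{\bf F}(t)\|_{H^m}\leq C_m\e^{-ck_j},\qquad\int_t^\infty\|\nabla\v(s)\|_\infty\dif s\leq CK_j^4\mu_{j-1}=o(k_j).
$$
\end{lemma}

\begin{proof}
By \eqref{b1}, each jet with $i<j$ contributes at most $CV_i$ to the integral. A jet with $i\geq j$ contributes at most $C/\mu_i$, because $t\geq t_i$. This proves the second bound.

At time $t\in I_j$ only the jets with $i\leq j+5$ are present. Their number and their Sobolev norms are bounded by powers of $1/r_j$, which $\e^{-ck_j}$ absorbs. It suffices to treat each term of
$$
{\bf F}=\sum_i\cN(U_i,P_i)+\sum_{i\neq l}\div(U_i\otimes U_l).
$$

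For $\cN(U_i,P_i)$ with $i\geq j$, use the second line of \eqref{b2}. For $i<j$ we have $s:=t/r_i^2\leq\mu_i^{1/2}$, so the first line applies. Fix an integer $l_0\geq1/\kappa$. If $j-i\leq l_0$, then $\mu_i^2\geq k_j$. Otherwise $s^{-1}\geq\mu_j^{l_0}$, and so $s^{-\kappa}\geq k_j$.

The products $Y_i\otimes Y_l$ vanish by Lemma \ref{Sep}. The products $M_i\otimes Y_l$ carry a factor $\exp\{-cD_l^2/t\}$, by Lemma \ref{Sep} and \eqref{b3}. Here $D_l^2/t\geq k_j$: use $t\leq2\mu_l^{10}r_l^2$ if $l\geq j$, and $t\leq t_{j-1}$ if $l<j$.

Finally consider $M_i\otimes M_l$ with $i<l$. Every point is at distance at least $r_{l-1}/10$ from $\Sigma_i$ or from $\Sigma_l$. By \eqref{b1} and \eqref{b3}, the product and its derivatives carry a factor
$$
\min\big\{\exp(-cr_{l-1}^2/t),\ \exp(-t/r_l^2)+\e^{-k_l}\big\}.
$$
If $l\geq j$, this is at most $2\e^{-ck_l}$, since $r_{l-1}/r_l=\mu_l$. If $l<j$, then $r_{l-1}^2/t\geq\mu_{j-1}^{3/2}\geq k_j$.
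\end{proof}

\begin{lemma}\label{Exact}
There is a Leray solution $\u=\v+\w$ of \eqref{NS} with $\u_0=\v(0)$ and
\begin{align}\label{w}
\|\w(t)\|_{H^m}\leq C_m\e^{-ck_j},\qquad t\leq\min(t_{j-1},1),\quad j\geq j_0.
\end{align}
It has all the properties listed before (i) in Theorem \ref{TH}.
\end{lemma}

\begin{proof}
For $s\in(0,1)$, let $\v+\w$ be the maximal smooth solution of \eqref{NS} with value $\v(s)$ at time $s$. Then
$$
\tfrac12\tfrac{\dif}{\dif t}\|\w\|_2^2+\|\nabla\w\|_2^2\leq\|\nabla\v\|_\infty\|\w\|_2^2+\|{\bf F}\|_2\|\w\|_2 .
$$
By Gronwall's inequality and Lemma \ref{Res}, for $t\leq\min(t_{j-1},1)$,
$$
\|\w(t)\|_2\leq\int_0^t\exp\Big\{\int_r^\infty\|\nabla\v\|_\infty\Big\}\|{\bf F}(r)\|_2\,\dif r\leq C\e^{-ck_j}.
$$
Integrating the energy inequality gives a bound of the same form for $\int_s^t\|\nabla\w\|_2^2$. For $m\geq1$,
$$
\tfrac{\dif}{\dif t}\|\nabla^m\w\|_2^2+\|\nabla^{m+1}\w\|_2^2\leq C_m\big(\|\v\|_{W^{m,\infty}}+\|\w\|_\infty\big)^2\|\w\|_{H^m}^2+C_m\|{\bf F}\|_{H^m}^2.
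$$
On $I_j$ we have $\|\v\|_{W^{m,\infty}}\leq C_mr_j^{-C_m}$. As long as $\|\w\|_\infty\leq1$, we integrate this inequality and bound $\int\|\w\|_{H^m}^2$ by the dissipation at order $m-1$. By induction we obtain \eqref{w}.

The case $m=2$ shows that $\|\w\|_\infty\leq1$ persists up to time $1$ when $j_0$ is large. At that time $\v=0$ and $\w$ is small in $H^2$. By the classical small data theory the solution is global, smooth and bounded. All bounds are uniform in $s$, so we may let $s\to0$ along a subsequence.

By scaling,
$$
\sup_t\|U_j\|_{H^s}\leq\mu_j^Cr_j^{1/2-s}\ \ (0\leq s\leq\tfrac12),\quad
\|\nabla U_j\|_{L^2_tL^2_x}\leq\mu_j^Cr_j^{1/2},\quad
\|U_j\|_{L^q_tL^p_x}\leq\mu_j^Cr_j^{3/p+2/q-1}.
$$
By \eqref{par} these are summable for $s<\frac12$ and $\frac3p+\frac2q>1$. Hence $\u_0$ has the stated regularity, \eqref{LPS} holds, and $\u\in C_tL^2_x\cap L^2_t\dot H^1_x$. The energy equality holds from each positive time, and thus from time zero.

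By \eqref{b3} and \eqref{w}, $\nabla\u$ is locally bounded away from $(0,0)$. Also $\u\in L^1([0,T];L^\infty)$ by \eqref{LPS}. So \eqref{SDE} has a unique global strong solution from each $(s,x)\neq(0,0)$.
\end{proof}

\subsection{Crossing one scale}
Let $\tau_j:=r_j^2/\mu_j$. In $j$-coordinates define two disjoint compact sets and two points:
\begin{align*}
O_j^0&:=\{|x_1|\leq K^5,\ |x_2|\leq K,\ |x_3|\leq1\},&y_j^0&:=(0,0,\tfrac12),\\
O_j^1&:=\{|x_1|\leq K^5,\ K^3\leq|x_2|\leq K^5,\ |x_3|\leq1\},&y_j^1&:=(0,K^4,\tfrac12).
\end{align*}
In the original units these sets and points tend to the origin as $j\to\infty$.

\begin{lemma}\label{Step}
There are $c,C>0$ such that, for $j>j_0$, $\iota\in\{0,1\}$ and $x\in O_j^\iota$,
$$
\mP_{0,y_j^\iota}(\omega_{\tau_j}\notin O_j^\iota)\leq CK_j^{-c},\qquad\mP_{\tau_j,x}(\omega_{\tau_{j-1}}\notin O_{j-1}^\iota)\leq CK_j^{-c}.
$$
\end{lemma}

\begin{proof}
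We use $j$-coordinates. The times $\tau_j$ and $\tau_{j-1}$ become $1/\mu$ and $T:=\mu^2/\mu_{j-1}=\mu^{1+o(1)}$.

{\it Step 1: the drift.} Let $F(t,x_\perp):=V\vartheta(t,x_2)\p_x\psi(t,x_3)$. We claim that
\begin{align}\label{drift}
|\u-Fe_1|\leq\mu^{-10}
\end{align}
on the set where $|x_1|,|x_2|\leq\mu^{4/3}$ and one of the following holds:
$$
\mbox{(a)}\ \ 1/\mu\leq t\leq T,\ |x_3|\leq\mu^{2/3};\qquad\mbox{(b)}\ \ 0\leq t\leq1/\mu,\ \tfrac14\leq x_3\leq1 .
$$
On this set $M_j=Fe_1$. The remainder $\w$ is controlled by \eqref{w}.

For $i<j$, the set is at distance at least $r_i/8$ from $\Sigma_i$, and $t\leq\tau_{j-1}$ in the original units. So $M_i$ is exponentially small in $\mu_{j-1}$ by \eqref{b3}. For $i>j$ use \eqref{b1} in case (a). In case (b) use \eqref{b3}, together with $t\leq\min(\tau_j,2r_{i-1}^2)$ in the original units. Either way $M_i$ is exponentially small in $k_{i-1}$.

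For $i<j+J$ the set lies in $\Xi_i$, where $Y_i=0$. For $i\geq j+J$, the field $Y_i$ has already vanished in case (a), and is supported in $|x_3|<\frac14$ in case (b). This proves \eqref{drift}.

{\it Step 2: reduction.} Start at $y_j^\iota$ at time $0$. With probability at least $1-C/\mu$, the Brownian term stays below $\frac18$ up to time $1/\mu$. By \eqref{drift} the path then stays in (b), and the drift moves $x_1$ by at most $CV/\mu=CK^4$. This gives the first assertion.

Now start at $x\in O_j^\iota$ at time $1/\mu$. Put $\bar X_t:=x+\sqrt2(W_t-W_{1/\mu})$ and
$$
\xi:=\int_{1/\mu}^T\vartheta(t,\bar X_t^2)\,\p_x\psi(t,\bar X_t^3)\,\dif t .
$$
By \eqref{dec}, $\int_0^T(\|F\|_\infty+\|\nabla F\|_\infty)\dif t\leq CV$ and $|\xi|\leq C$. With probability at least $1-1/\mu$ we have $|\bar X_t-x|\leq\mu^{3/5}$ for all $t\leq T$. On this event \eqref{drift} shows first that $X_\perp$ stays within $T\mu^{-10}$ of $\bar X_\perp$, and then that
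$$
X_T=V\xi e_1+O(\mu^{3/5}).
$$
The same estimates show that the path does not leave (a). Passing to $(j-1)$-coordinates divides lengths by $\mu$ and rotates by $\pi/J$. The new coordinates of $X_T$ therefore satisfy
$$
|x_1'|\leq CK^4,\qquad|x_2'|=K^4|\xi|\sin(\pi/J)+o(1),\qquad|x_3'|\leq1.
$$
As $K_{j-1}=K/2$, it remains to show that, outside an event of probability $CK^{-c}$,
$$
|\xi|\leq K^{-3}/4\ \ \mbox{if }\iota=0,\qquad|\xi|\geq K^{-1/2}\ \ \mbox{if }\iota=1.
$$

{\it Step 3: the case $\iota=0$.} Since $\vartheta_0(z)\leq z^4K^{-8}$, we have $\vartheta(t,z)\leq C(z^4+t^2)K^{-8}$. Here $|x_2|\leq K$, so \eqref{dec} gives $\mE|\xi|\leq CK^{-4}$. Markov's inequality concludes.

{\it Step 4: the case $\iota=1$.} We vary the noise in one Cameron-Martin direction. Let
$$
\Theta(t,\cdot):=\p_x^2\,\e^{t\p_x^2}\sum_{i\in\mZ}(-1)^i\beta(\cdot-i-\tfrac12).
$$
We have $0\leq1-a_i\leq C(1+i^2)/k$, where $a_i:=0$ outside its range. Hence $|\p_x^2\psi-\Theta|(t,z)\leq C(1+z^2)/k$ for $1\leq t\leq2$. The function $\Theta(1,\cdot)$ is periodic, real analytic, nonzero and independent of $j$. It has finitely many zeros per period, each of finite order. Since $\bar X_1^3$ is Gaussian with variance at least one, the probability of $|\Theta(1,\bar X^3_1)|\leq\varepsilon$ is at most $C\varepsilon^c$.

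Let $\eta:=K^{-1/8}$, and let $h\geq0$ be the tent function on $[1,1+\eta]$ with $\int h'^2=1$. Thus $h\leq\sqrt\eta$ and $\int h=\eta^{3/2}/4$. The standard Gaussian variable $Z:=\int h'\dif W^3$ is independent of $(W^2,\tilde W)$, where $\tilde W:=W^3-Zh$. Outside an event of probability $C\eta^c$, which depends only on $(W^2,\tilde W)$, we have
$$
\sup_{[1,2]}|\bar X^2_t-x_2|\leq K,\quad|\bar X_1^3|\leq K,\quad\sup_{[1,1+\eta]}|\tilde W_t-\tilde W_1|\leq\eta^{1/3},\quad|\Theta(1,\bar X_1^3)|\geq\eta^{1/4}.
$$
Fix such $(W^2,\tilde W)$ and regard $\xi$ as a function of $Z$, for $|Z|\leq\eta^{-1/6}$. On $[1,1+\eta]$ we have $\vartheta(t,\bar X^2_t)\geq\frac12$, and $\p_x^2\psi(t,\bar X^3_t)$ differs from $\Theta(1,\bar X^3_1)$ by at most $C\eta^{1/3}$. Therefore
$$
\p_Z\xi=\sqrt2\int h(t)\,\vartheta(t,\bar X^2_t)\,\p_x^2\psi(t,\bar X^3_t)\,\dif t
$$
has constant sign and absolute value at least $c\eta^{7/4}$. It follows that the probability of $|\xi|\leq K^{-1/2}$ is at most $CK^{-1/2}\eta^{-7/4}+C\eta^c\leq CK^{-c}$.
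\end{proof}

\begin{proof}[Proof of Theorem \ref{TH}]
Take $\u$ from Lemma \ref{Exact}. By Lemma \ref{Step} and the Markov property, for $j>l\geq j_0$,
\begin{align}\label{chain}
\mP_{0,y_j^\iota}\big(\omega_{\tau_i}\in O_i^\iota\ \mbox{ for all }l\leq i\leq j\big)\geq1-C2^{-cl}.
\end{align}
The same bound holds for $\mP_{\tau_j,x}$ with $x\in O_j^\iota$.

Since $\u\in L^1([0,T];L^\infty)$ for every $T$, the laws $\mP_{0,y_j^\iota}$ are tight. Let $\mP^\iota$ be a limit point. For $f\in C^2_c$, the functional $\int_0^t(\Delta f+\u\cdot\nabla f)(r,\omega_r)\dif r$ is bounded and continuous in $\omega$, by dominated convergence. Hence $\mP^\iota\in\sM^\u_{0,0}$, and (ii) holds.

The sets $O_i^\iota$ are closed. By \eqref{chain} and the portmanteau theorem, $\mP^\iota$ gives full mass to the event
$$
\{\omega_{\tau_i}\in O_i^\iota\ \mbox{ for all sufficiently large }i\}.
$$
The two events, for $\iota=0$ and $\iota=1$, are disjoint and belong to every $\mathscr F_t$ with $t>0$. This proves (i).

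Finally choose $l$ with $C2^{-cl}\leq\frac14$, and let $T:=\tau_l$. Take $f\in C_c^\infty(\mR^3;[0,1])$ equal to $\iota$ on $O_l^\iota$. Then $h(s,x):=\mE^{\mP_{s,x}}f(\omega_T)$ is the bounded solution of the Kolmogorov equation. By \eqref{chain}, $|h-\iota|\leq\frac14$ at $(0,y_j^\iota)$ and on $\{\tau_j\}\times O_j^\iota$, for all $j>l$. This proves (iii).
\end{proof}

\section{Appendix: Antidivergences and symbol spaces}

The first lemma is a Gevrey form of the antidivergences of Bogovskii \cite{Bo} and Isett and Oh \cite{IO}.

\begin{lemma}\label{Div}
Let $\Omega'\in\{\Omega,\Omega_0\}$, $0\leq\sigma<\sigma'\leq\frac14$ and $0<\rho\leq\sigma'-\sigma$. There are linear maps $\cB$ and $\cR$, taking fields supported in $\Omega'^\sigma$ to fields supported in $\Omega'^{\sigma'}$ and commuting with the reflections in $y_2$ and $y_3$, such that:
\begin{enumerate}[(i)]
\item If $\int h=0$, then $\div\cB h=h$ and $\|\cB h\|_\rho\leq C\|h\|_\rho$.
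\item If $\int G=0$ and $\int y\times G=0$, then $\cR G$ is symmetric, $\div\cR G=G$, and $\|\cR G\|_{\rho/2}\leq C\rho^{-1}\|G\|_\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $\Omega'$ is a union of at most six boxes, connected through overlaps with nonempty interior. Split $h$ by cutoffs at scale $\sigma'-\sigma$ into pieces supported in the enlarged boxes. Moving mass with fixed bumps in the overlaps, we may assume that each piece has mean zero.

On a box, let $b_i(y_i)$ be fixed bumps of integral one, and let $T_ih:=b_i\int h\,\dif y_i$. Then
$$
h=(1-T_1)h+(1-T_2)T_1h+(1-T_3)T_2T_1h .
$$
The $i$-th term has a primitive in $y_i$ supported in the box. These primitives are the components of $\cB h$. All the operations are bounded on $\cG_\rho$.

For (ii), apply (i) with half of the margin to write $G_i=\p_jT_{ij}$. The antisymmetric part of $T$ has mean zero, since $\int y\times G=0$. So it equals $\p_kB_{ijk}$, with $B$ antisymmetric in $i,j$. Take
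$$
(\cR G)_{ij}:=\tfrac12(T_{ij}+T_{ji})+\p_k(B_{ikj}+B_{jki}).
$$
Finally, average both maps over the reflections.
\end{proof}

In the variable $x=Ay$, the moment conditions in (ii) for $G^\sharp$ are equivalent to $\int G\,\dif x=0$ and $\int x\times G\,\dif x=0$, because $A$ is diagonal.

\medskip

Let $R=g^{-4}$ and $\varrho:=R+|x_\perp|$. For functions of $(y_1,x_\perp)$, define $S^\sigma_\theta$ by the norm
$$
\sum_\alpha\theta^{|\alpha|}|\alpha|!^{-4}\sup\varrho^{|\alpha_\perp|-\sigma}|\p^\alpha a|.
$$

\begin{lemma}\label{Symb}
Let $|\sigma|\leq4$, $cg^5\leq\theta\leq g^5$ and $\theta':=(1-1/\La)\theta$.
\begin{enumerate}[(i)]
\item $S^\sigma_\theta\cdot S^{\sigma'}_\theta\subset S^{\sigma+\sigma'}_\theta$. The maps $\p_{y_1}:S^\sigma_\theta\to S^\sigma_{\theta'}$ and $\nabla_\perp:S^\sigma_\theta\to S^{\sigma-1}_{\theta'}$ have norm at most $C\La^4/\theta$.
\item Let $|\la|\leq g^{-2}$ and ${\rm dist}(\la,[0,\infty))\geq g^2$. Let $k_\la$ be the kernel of $(-\Delta_\perp-\la)^{-1}$, restricted to $|x_\perp|\leq R/\La$. The discarded part has $L^1$ norm at most $\e^{-2\La}$, and convolution with $k_\la$ maps $S^\sigma_\theta$ to $S^\sigma_{\theta'}$ with norm at most $Cg^{-6}$.
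\item The formula
$$
\Delta_\perp^{-1}a(y_1,x_\perp):=\frac1{2\pi}\int_{\mR^2}\log\frac{|x_\perp-z|}{|z|}\,a(y_1,z)\,\dif z
$$
defines a right inverse of $\Delta_\perp$ from $S^{-3/2}_\theta$ to $S^{1/2}_{\theta'}$, with norm at most $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Leibniz' rule and $\sup_m(m+1)^4(1-1/\La)^m\leq C\La^4$.

In (ii), the kernel is $\frac1{2\pi}K_0(\sqrt{-\la}\,|x_\perp|)$, where $K_0$ is the Bessel function. We have $|K_0(z)|\leq K_0(\Re z)$ and $\Re\sqrt{-\la}\geq g^3/2$. This gives the two $L^1$ bounds. A translation by at most $R/\La$ changes $\varrho$ by a factor in $[1-1/\La,1+1/\La]$, which gives the mapping property.

For (iii), scaling gives $\int|\log(|x_\perp-z|/|z|)|\,|z|^{-3/2}\dif z=C|x_\perp|^{1/2}$. This treats the multi-indices with $\alpha_\perp=0$. Otherwise fix a point, let $\varrho$ denote the value of the weight there, and split $a=\chi a+(1-\chi)a$. Here $\chi$ is a cutoff supported within distance $\varrho/\La$ of the point and equal to $1$ within half that distance.

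In the near part, put one transverse derivative on the kernel and the remaining derivatives $\p^{\alpha'}$ on $\chi a$. This gives $C\varrho\sup|\p^{\alpha'}(\chi a)|$, which is summable against the weights by Leibniz' rule, since $\theta\La\leq1$.

In the far part, put all transverse derivatives on the kernel. Since $\int|x_\perp-z|^{-1}(R+|z|)^{-3/2}\dif z\leq C\varrho^{-1/2}$, this gives
$$
C(C\La)^{|\alpha_\perp|}|\alpha_\perp|!\,\varrho^{1/2-|\alpha_\perp|}\sup_{y_1,z}(R+|z|)^{3/2}|\p_{y_1}^{\alpha_1}a|.
$$
This is summable because $C\La\theta\leq\frac12$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo} M. E. Bogovskii: Solution of the first boundary value problem for an equation of continuity of an incompressible medium. {\it Dokl. Akad. Nauk SSSR} 248 (1979).

\bibitem{CGP} J.-Y. Chemin, I. Gallagher and M. Paicu: Global regularity for some classes of large solutions to the Navier-Stokes equations. {\it Ann. of Math.} 173 (2011).

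\bibitem{CP} M. P. Coiculescu and S. Palasek: Non-uniqueness of smooth solutions of the Navier-Stokes equations from critical data. arXiv:2503.14699.

\bibitem{CI} P. Constantin and G. Iyer: A stochastic Lagrangian representation of the three-dimensional incompressible Navier-Stokes equations. {\it Comm. Pure Appl. Math.} 61 (2008).

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr.: Dissipative continuous Euler flows. {\it Invent. Math.} 193 (2013).

\bibitem{Ga} L. Galeati: Almost-everywhere uniqueness of Lagrangian trajectories for 3D Navier-Stokes revisited. arXiv:2406.12788.

\bibitem{GG} L. Galeati and M. Gerencs\'er: Solution theory of fractional SDEs in complete subcritical regimes. {\it Forum Math. Sigma} 13 (2025).

\bibitem{HR} E. Hess-Childs and K. Rowan: Sharp pathwise nonuniqueness for additive SDEs. arXiv:2604.23883.

\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song and W. Zhang: A viscous cascade construction of nonunique Leray-Hopf solutions to the unforced 3D Navier-Stokes equations. arXiv:2611.06117.

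\bibitem{HWY} T. Y. Hou, Y. Wang and C. Yang: Nonuniqueness of Leray-Hopf solutions to the unforced incompressible 3D Navier-Stokes equation. arXiv:2509.25116.

\bibitem{IO} P. Isett and S.-J. Oh: On nonperiodic Euler flows with H\"older regularity. {\it Arch. Ration. Mech. Anal.} 221 (2016).

\bibitem{KR} N. V. Krylov and M. R\"ockner: Strong solutions of stochastic equations with singular time dependent drift. {\it Probab. Theory Related Fields} 131 (2005).

\bibitem{LR} Z. Lei and X. Ren: Finite-time blowup for Navier-Stokes with smooth forcing, Part II: Residual correction via oscillatory pulses. arXiv:2611.06869.

\bibitem{LZ} D. Luo and G. Zhao: Strong solvability and its failure for critical SDEs. arXiv:2610.41128.

\bibitem{RZ} M. R\"ockner and G. Zhao: SDEs with critical time dependent drifts: weak solutions. {\it Bernoulli} 29 (2023).

\bibitem{SSSZ} G. Seregin, L. Silvestre, V. \v Sver\'ak and A. Zlato\v s: On divergence-free drifts. {\it J. Differential Equations} 252 (2012).

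\bibitem{SVZ} L. Silvestre, V. Vicol and A. Zlato\v s: On the loss of continuity for super-critical drift-diffusion equations. {\it Arch. Ration. Mech. Anal.} 207 (2013).

\bibitem{Wu} B. Wu: On supercritical divergence-free drifts. arXiv:2106.02408.

\bibitem{ZZ} X. Zhang and G. Zhao: Stochastic Lagrangian path for Leray solutions of 3D Navier-Stokes equations. arXiv:1904.04387.

\bibitem{Zh} G. Zhao: Stochastic Lagrangian flows for SDEs with rough coefficients. arXiv:1911.05562.

\end{thebibliography}

\end{document}
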